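\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathcal E}
\newcommand{\RB}{\mathcal{RB}}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\cone}{\mathcal C}
\newcommand{\ind}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\lVert #1\rVert_{\mathrm{av}}}
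\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rs}{\rho^{\mathrm s}}
\newcommand{\rp}{\rho^{+}}
\newcommand{\ulim}{\lim\nolimits_{\mathcal U}}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks[1]

\begin{document}
\title[{Smallest complemented subspaces of $L_1[0,1]$}]{The smallest non-Schur complemented subspace of $L_1[0,1]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every complemented subspace of $L_1[0,1]$ without the Schur property contains a complemented copy of one fixed space, Acuaviva's space $\RB$. There is also a smallest complemented subspace containing $\ell_p$ for some $1<p<2$, and it contains $\ell_p$ for all $1\le p\le2$. Both spaces are primary. A complemented subspace containing $L_p[0,1]$ for some $1<p<2$ is isomorphic to $L_1[0,1]$. Complemented Schur spaces failing the Radon--Nikod\'ym property occur inside every infinite-dimensional complemented subspace not isomorphic to $\ell_1$, but there is no smallest such space.
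\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

One way to organise the complemented subspaces of a Banach space is to order them by complemented embeddability and to look for smallest members of natural classes. In $L_p[0,1]$, $1<p<\infty$, $p\ne2$, there are uncountably many isomorphism types~\cite{BRS}, yet the bottom of this order is simple. By the work of Johnson and Odell~\cite{JO}, an infinite-dimensional complemented subspace is either isomorphic to $\ell_p$ or contains a complemented copy of $\ell_2$.

For $L_1=L_1[0,1]$, the two ends of the order have long been understood. An infinite-dimensional complemented subspace contains $\ell_1$ complementably~\cite{Pel}, and it is isomorphic to $\ell_1$ if it has the Radon--Nikod\'ym property~\cite{LS}. It is isomorphic to $L_1$ if it contains $L_1$~\cite{ES}. Lindenstrauss and Rosenthal~\cite{LR} asked whether anything lies in between. The main positive information about the middle range is Bourgain's theorem~\cite{Bou} that an operator on $L_1$ which is not Dunford--Pettis fixes a copy of $\ell_1(\ell_2)$. So a complemented subspace without the Schur property contains $\ell_1(\ell_2)$. This copy is never complemented, because $L_1$ has the Dunford--Pettis property.

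Acuaviva~\cite{Acu} recently answered the question with two examples. One has the Schur property and fails the Radon--Nikod\'ym property. The other, denoted by $\RB$, contains $\ell_2$ but not $L_1$. He also announced that his method gives continuum many isomorphism types. Related questions about ideals of operators on $L_1$ are treated by Nasseri~\cite{Nas}.

We strengthen both existence theorems of~\cite{Acu} by replacing $L_1$ with an arbitrary complemented subspace, subject only to the obviously necessary conditions. In the non-Schur case, the example itself turns out to be unavoidable.

\begin{maintheorem}\label{thm:A}
A complemented subspace of $L_1$ fails the Schur property if and only if it contains a complemented copy of $\RB$.
\end{maintheorem}

All reflexive subspaces of $\RB$ are isomorphic to Hilbert spaces. The next theorem describes what happens when other reflexive subspaces are present.

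\begin{maintheorem}\label{thm:B}
There is a complemented subspace $\W$ of $L_1$, isomorphic to neither $\RB$ nor $L_1$, such that the following conditions are equivalent for every complemented subspace $X$ of $L_1$.
\begin{enumerate}
\item $X$ has a reflexive subspace that is not isomorphic to a Hilbert space.
\item $X$ contains $\ell_p$ for every $1\le p\le2$.
\item $X$ contains a complemented copy of $\W$.
\end{enumerate}
Moreover, if $X$ contains $L_p[0,1]$ for some $1<p<2$, then $X$ is isomorphic to $L_1$.
\end{maintheorem}

Thus, for an infinite-dimensional complemented subspace $X$ of $L_1$, the set of $p\ge1$ for which $X$ contains $\ell_p$ is one of
\begin{equation*}
\{1\},\qquad \{1,2\},\qquad [1,2].
\end{equation*}
The three classes have the smallest members $\ell_1$, $\RB$ and $\W$, respectively. Corollary~\ref{cor:primary} shows that $\RB$ and $\W$ are primary, and that every complemented subspace of $\RB$ either has the Schur property or is isomorphic to $\RB$.

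One would like, finally, a single space that embeds complementably in every counterexample to the question of Lindenstrauss and Rosenthal. The Schur phenomenon does occur in every counterexample, but no single space accounts for it, and neither does any countable family.

\begin{maintheorem}\label{thm:C}
Every infinite-dimensional complemented subspace of $L_1$ that is not isomorphic to $\ell_1$ has a complemented subspace with the Schur property and without the Radon--Nikod\'ym property. Given countably many complemented subspaces $X_i$ of $L_1$ failing the Radon--Nikod\'ym property, there is a complemented Schur subspace of $\RB$ that fails this property and contains no complemented copy of any $X_i$.
\end{maintheorem}

By transfinite induction, every non-Schur complemented subspace therefore has uncountably many pairwise nonisomorphic complemented Schur subspaces. We do not determine whether some complemented subspace is \emph{minimal} among those failing the Radon--Nikod\'ym property.

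Several ingredients of the proofs are borrowed. The spaces come from the resolvent construction of~\cite{Acu}, which has its roots in Rosenthal's biased coin~\cite{Ros76}; our only change is to allow larger alphabets. Our seminorms are localised asymptotic versions of the maximal correlation of two random variables; see~\cite{Wit}. We pass from vectors to symbols by random hyperplanes~\cite{GW} and by min-wise sampling~\cite{Bro,MJ}. The extraction of almost independent symbols is in the spirit of Aldous's subsequence principle~\cite{Ald}. The argument for $L_p$ adapts the square-function method of~\cite{ES} and~\cite[Section~9]{JMST}.

Section~\ref{sec:construction} defines the spaces. Section~\ref{sec:seminorms} introduces seminorms that measure how much correlation an operator preserves between rapidly oscillating functions. They are submultiplicative, by Proposition~\ref{prop:submult}. Hence a projection that preserves some correlation must preserve almost perfect correlation on a part of its kernel whose size is bounded below. Section~\ref{sec:factorisation} uses that part to reproduce the resolvents, and then the identity, of $\RB$ or $\W$. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:non-schur}, and Theorem~\ref{thm:C} in Section~\ref{sec:schur}.

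\section{Preliminaries}

The scalars may be real or complex. An operator $S$ \emph{factors through} $T$ if $S=VTU$ for some operators $U,V$. If $P$ is a projection with range $X$, then $I_Y$ factors through $P$ exactly when $X$ contains a complemented copy of $Y$. We use Pe\l czy\'nski's decomposition method~\cite{Pel} in this form: if $Y\cong\ell_1(Y)$ and each of $X,Y$ contains a complemented copy of the other, then $X\cong Y$. The norm of a measure is its total variation. We write $\ind_E$ both for an indicator and for multiplication by it.

Let $Z=[0,1]$, with Lebesgue measure $m$. All standard nonatomic probability spaces are isomorphic up to null sets, so what we say about operators on $L_1$ applies to operators between the $L_1$-spaces of any two of them. Each $T\in\mathcal L(L_1)$ has a unique \emph{kernel}, a finite scalar Borel measure $\tau_T$ on $Z^2$ with
\begin{equation*}
\int g\,Tf\,dm=\int f(x)g(y)\,d\tau_T(x,y)
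\end{equation*}
for bounded Borel $f,g$; see~\cite{Kal}. Its variation $\kappa_T=|\tau_T|$ is the kernel of the modulus $|T|$, and $|ST|\le|S||T|$. The marginals of $\kappa_T$ have densities $|T|^*\ind$ and $|T|\ind$, and $\norm{|T|^*\ind}_\infty=\norm T$. We disintegrate $d\kappa_T(x,y)=dm(x)\,d\kappa_T^x(y)$. The operator $T$ is representable exactly when $\tau_T\ll m\otimes m$, and then it factors through $\ell_1$ by~\cite{LS}.

We also need the weaker norm
\begin{equation*}
\av T=\norm{\tau_T}=\norm{|T|\ind}_1=\norm{|T|^*\ind}_1\le\norm T .
\end{equation*}
It satisfies $\av{ST}\le\norm S\av T$. Markov's inequality, applied to $|T|^*\ind$, gives a Borel set $E$ with
\begin{equation}\label{eq:markov}
m(E)\ge\tfrac12,\qquad \norm{T\ind_E}\le2\av T .
\end{equation}

The first lemma isolates a part of the kernel by multiplying the input and the output by functions.

\begin{lemma}\label{lem:local}
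Let $T\in\mathcal L(L_1)$ and $c,\varepsilon>0$. Suppose that $D_0\subset A_0\times B$ are Borel sets with $\kappa_T(D_0)>c\,m(A_0)$. There are a Borel set $A\subset A_0$ of positive measure and a Borel function $h$ with $|h|\le\ind_B$ such that $D=D_0\cap(A\times Z)$ satisfies
\begin{equation*}
\kappa_T^x\{y:(x,y)\in D\}>c\quad(x\in A),\qquad
\norm{\ind_A(x)h(y)\tau_T-\ind_D\kappa_T}\le\varepsilon\kappa_T(D).
\end{equation*}
\end{lemma}
\begin{proof}
After shrinking $A_0$ and restricting $D_0$ accordingly, we may assume that the first inequality holds throughout $A_0$ and that $m(A_0)>0$. Write $\kappa_T=s\tau_T$ with $|s|=1$. Step functions on product partitions are dense in $L_1(\kappa_T)$. So there are a finite partition $(A_i)$ of $A_0$ and functions $h_i$ with
\begin{equation*}
\sum_i\int_{A_i\times Z}|h_i(y)-s\ind_{D_0}|\,d\kappa_T<\varepsilon\sum_i\kappa_T\bigl(D_0\cap(A_i\times Z)\bigr).
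\end{equation*}
Truncating $h_i$ so that $|h_i|\le\ind_B$ does not increase the left side. The strict inequality holds for one index $i$, and we take $A=A_i$, $h=h_i$.
\end{proof}

\begin{lemma}\label{lem:product}
Let $(\chi_j)_{j\ge1}$ be random variables with values in finite sets, adapted to a filtration $(\mathcal F_j)_{j\ge0}$. If the conditional law of $\chi_j$ given $\mathcal F_{j-1}$ is almost surely within $\varepsilon_j$ of a fixed law $p_j$, then the law of $(\chi_j)$ is within $\sum_j\varepsilon_j$ of $\bigotimes_jp_j$.
\end{lemma}
\begin{proof}
The law of $(\chi_1,\ldots,\chi_n)$ is within $\varepsilon_n$ of the product of $p_n$ with the law of $(\chi_1,\ldots,\chi_{n-1})$. Use induction, and note that total variation can be computed on cylinder sets.
\end{proof}

Finally, we recall Rosenthal's disjointness lemma~\cite[Lemma~1.1]{Ros70}. If $(\omega_n)$ is a bounded sequence of positive measures, the sets $B_n$ are disjoint and $\varepsilon>0$, then some infinite $M\subset\N$ satisfies $\omega_n(\bigcup_{l\in M\setminus\{n\}}B_l)\le\varepsilon$ for all $n\in M$.

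\section{The general construction}\label{sec:construction}

For a finite group $\Gamma=\{-1,1\}^k$ with uniform measure $m_\Gamma$, and for $0\le r\le1$, put
\begin{equation*}
\pi_\Gamma^r=r\delta_{\mathbf1}+(1-r)m_\Gamma,\qquad p_\Gamma^r(a,b)=|\Gamma|^{-1}\pi_\Gamma^r(\{ab\})\quad(a,b\in\Gamma).
\end{equation*}
Thus $p_\Gamma^r$ is the joint law of a uniform symbol and a copy of it that is resampled with probability $1-r$. Since $\pi_\Gamma^r*\pi_\Gamma^{r'}=\pi_\Gamma^{rr'}$, multiplying the second symbol by an independent one with law $\pi_\Gamma^{r'}$ turns $p_\Gamma^r$ into $p_\Gamma^{rr'}$.

Fix sequences $d=(d_j)$ and $\lambda=(\lambda_j)$ of positive integers. Let $\Gamma_j=\{-1,1\}^{d_j}$ and $G=\prod_j\Gamma_j$, with Haar measure $m_G$. For $u\ge0$ and $t>0$, define
\begin{equation*}
\mu_u=\bigotimes_j\pi_{\Gamma_j}^{\exp(-u\lambda_j)},\qquad \nu_t=\int_0^\infty t^{-1}e^{-u/t}\mu_u\,du .
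\end{equation*}
Let $C_u$ and $R_t$ be convolution by these measures on $L_1(G)$, and put $S_n=R_{2^{-n}}$. A character $\chi$ of $G$ is an eigenvector of $C_u$ and $R_t$, with eigenvalues $e^{-u\lambda_\chi}$ and $(1+t\lambda_\chi)^{-1}$. Here $\lambda_\chi$ is the sum of the $\lambda_j$ over the coordinates on which $\chi$ depends. Checking on characters, we find that the contractions $R_t$ commute, tend strongly to $I$ as $t\downarrow0$, and satisfy
\begin{equation*}
(I-R_s)R_t=\frac stR_s(I-R_t),\qquad S_{n-1}(I-S_n)=S_n-S_{n-1}.
\end{equation*}
The first identity and the definition of $\nu_t$ give
\begin{equation}\label{eq:resolvent}
\norm{(I-R_s)R_t}\le2\min\{1,s/t\},\qquad \norm{R_t-e^{-u/t}C_uR_t}\le1-e^{-u/t}.
\end{equation}

Following~\cite{Acu}, let $\X_{d,\lambda}$ be the Banach space of $f\in L_1(G)$ for which
\begin{equation*}
\norm f_{\X_{d,\lambda}}=\norm f_1+\sum_{n=1}^\infty2^{n/2}\norm{(I-S_n)f}_1<\infty .
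\end{equation*}
The choice $d_j=\lambda_j=1$ gives $\RB$. We define $\W$ by the choice $d_j=j$, $\lambda_j=1$.

Let $\E$ be the $\ell_1$-sum of copies of $L_1(G)$ indexed by $i\ge0$. It is lattice isometric to $L_1$, and we identify the two. Define an isometry $J\colon\X_{d,\lambda}\to\E$ by $(Jf)_0=f$ and $(Jf)_i=2^{i/2}(I-S_i)f$ for $i\ge1$. Put $K_0=S_0$ and $K_i=2^{-i/2}S_{i-1}$ for $i\ge1$. Apart from its last assertion, the next proposition is due to Acuaviva~\cite[Section~3]{Acu} when $d_j=1$, and we repeat his argument.

\begin{proposition}\label{prop:projection}
The formula $K(f_i)_{i\ge0}=\sum_iK_if_i$ defines an operator $K\colon\E\to\X_{d,\lambda}$ with $KJ=I$. Hence $Q=JK$ is a projection onto a copy of $\X_{d,\lambda}$. For each $i$, the norm of $K_i(I-R_t)\colon L_1(G)\to\X_{d,\lambda}$ tends to zero as $t\downarrow0$.
\end{proposition}
\begin{proof}
By~\eqref{eq:resolvent}, the norm of $K_i\colon L_1(G)\to\X_{d,\lambda}$ is at most
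\begin{equation*}
\norm{K_i}_{1\to1}+\sum_{n\ge1}2^{n/2}\norm{(I-S_n)K_i}_{1\to1}
\le1+2\sum_{n\ge1}2^{(n-i)/2}\min\{1,2^{i-n}\},
\end{equation*}
which is bounded in $i$. The partial sums of $KJf$ telescope to $S_Nf$, so $KJf=f$. Replacing $K_i$ by $K_i(I-R_t)$ at most doubles each term on the left, and each term then tends to zero with $t$ by~\eqref{eq:resolvent}. Dominated convergence gives the last assertion.
\end{proof}

The following lemma will be our tool for showing that a space does not embed complementably in $\X_{d,\lambda}$.

\begin{lemma}\label{lem:approx}
Every $T\in\mathcal L(L_1)$ that factors through $I_{\X_{d,\lambda}}$ is a limit in $\av\cdot$ of finite sums of operators of the form $VC_uU$ with $u>0$.
\end{lemma}
\begin{proof}
Write $T=VQU$, and let $\Pi_N$ project $\E$ onto its first $N$ coordinates. Then
\begin{equation*}
\av{T-V\Pi_NQ\Pi_NU}\le\norm{VQ}\,\norm{(I-\Pi_N)|U|\ind}+\norm V\,\norm{(I-\Pi_N)|Q||U|\ind}\longrightarrow0 .
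\end{equation*}
Each block of $Q$ factors through some $R_t$. By~\eqref{eq:resolvent}, $R_t$ is a norm limit of operators factoring through $C_u$ with $u>0$.
\end{proof}

\section{The correlation seminorms}\label{sec:seminorms}

Let $\cone$ be either the real space $\ell_2$ or its positive cone $\ell_2^+$. Fix a free ultrafilter $\mathcal U$ on $\N$. For a uniformly bounded sequence of functions, $\ulim$ denotes the weak$^*$ limit in the relevant $L_\infty$-space. Weak$^*$ limits commute with conditional expectations, with multiplication by bounded functions, and with composition by a map whose image measure is absolutely continuous. We use these facts freely.

A \emph{null sequence} is a uniformly bounded sequence $F=(F_j)$ of Borel maps $Z\to\cone$ such that
\begin{equation*}
\ulim\Bigl\lVert\int\varphi F_j\,dm\Bigr\rVert=0\qquad\text{for every real }\varphi\in L_1 .
\end{equation*}
It suffices to test bounded $\varphi$, and for $\cone=\ell_2^+$ it suffices to test $\varphi=\ind$. For null sequences $F,H$ and $T\in\mathcal L(L_1)$, put
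\begin{equation*}
[F]=\bigl(\ulim\norm{F_j}^2\bigr)^{1/2}\in L_\infty(m),\qquad
[F,H](x,y)=\ulim\ip{F_j(x)}{H_j(y)}\in L_\infty(\kappa_T).
\end{equation*}
We call $F$ \emph{normalised} if $[F]\le1$. If $F$ and $H$ are normalised, then $|[F,H]|\le1$. For $q\in\N$, define
\begin{equation}\label{eq:rho}
\rho_q(T)=\sup\int w(x)\,[F,H]_+^q\,d\kappa_T(x,y),\qquad \rho(T)=\inf_q\rho_q(T).
\end{equation}
The supremum is over probability densities $w$ and normalised null sequences $F,H$, and $t_+=\max\{t,0\}$. When the cone matters, we write $\rs_q,\rs$ for $\cone=\ell_2$ and $\rp_q,\rp$ for $\cone=\ell_2^+$.

Each $\rho_q$ is a seminorm, is at most the operator norm, and is monotone in $|T|$. These seminorms decrease with $q$, so $\rho$ is also a seminorm. For any $q$, we have $\rho_q(T)=0$ exactly when $\int[F,H]_+\,d\kappa_T=0$ for all null sequences $F,H$. This condition does not depend on $q$, and it is preserved by limits in $\av\cdot$.

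\begin{proposition}\label{prop:submult}
For all $S,T\in\mathcal L(L_1)$ and $q\in\N$, we have $\rho_q(ST)\le\rho_q(S)\rho_q(T)$.
\end{proposition}
\begin{proof}
We may assume that $S$ and $T$ are positive. Fix $w,F,H$ as in~\eqref{eq:rho}, and consider the measure
\begin{equation*}
d\Lambda(x,y,z)=w(x)\,d\kappa_T(x,y)\,d\kappa_S^y(z)
\end{equation*}
on $Z^3$. Its $(x,z)$-marginal is $w(x)\kappa_{ST}$, so we must estimate $\int g_+^q\,d\Lambda$, where $g=[F,H](x,z)$. Let $g_n$ be the conditional expectation of $g$ given $y$, $z$ and the dyadic interval of generation $n$ that contains $x$. By martingale convergence, it is enough to prove for each such interval $A$ that
\begin{equation}\label{eq:cell}
\int_{\{x\in A\}}(g_n)_+^q\,d\Lambda\le\rho_q(S)\rho_q(T)\int_Aw\,dm .
\end{equation}

Put $\sigma=w(x)\ind_A(x)\kappa_T$. Its $y$-marginal has density $v=T(w\ind_A)$. Let $M_j(y)$ be the conditional expectation of $F_j(x)$ given $y$ under $\sigma$, with $M_j=0$ where $v=0$. The maps $M_j$ are uniformly bounded and take values in $\cone$. For $\varphi\in L_1$ we have $\int\varphi M_j\,dm=\int\psi F_j\,dm$, where $\psi\in L_1$ is the density of the $x$-marginal of $(\varphi/v)(y)\sigma$. So $M=(M_j)$ is a null sequence.

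Under $\ind_A(x)\Lambda$, the variables $x$ and $z$ are conditionally independent given $y$, and the $(y,z)$-marginal is $v(y)\kappa_S$. Hence $g_n=[M,H](y,z)$ on $\{x\in A\}$. Put $a=[M]$. For $\delta>0$, the null sequence $M'=M/(a+\delta)$ is normalised, and therefore
\begin{equation*}
\int_{\{x\in A\}}(g_n)_+^q\,d\Lambda=\int v(y)(a(y)+\delta)^q\,[M',H]_+^q\,d\kappa_S\le\rho_q(S)\int v\,(a+\delta)^q\,dm .
\end{equation*}
On the other hand, the conditional expectation of $[F,M'](x,y)$ given $y$ under $\sigma$ is $\ulim\ip{M_j}{M_j'}=a^2/(a+\delta)$. Jensen's inequality gives
\begin{equation*}
\int v\Bigl(\frac{a^2}{a+\delta}\Bigr)^q dm\le\int[F,M']_+^q\,d\sigma\le\rho_q(T)\int_Aw\,dm .
\end{equation*}
Letting $\delta\downarrow0$ in both estimates proves~\eqref{eq:cell}.
\end{proof}

In particular, $\rho_q(VTU)\le\norm V\rho_q(T)\norm U$, and the same holds for $\rho$.

\begin{proposition}\label{prop:detect}
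Let $P$ be a projection on $L_1$ with range $X$.
\begin{enumerate}
\item If $X$ fails the Schur property, then $\rs(P)\ge1$.
\item If $X$ has a reflexive subspace that is not isomorphic to a Hilbert space, then $\rp(P)\ge1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Proposition~\ref{prop:submult} gives $\rho_q(P)\le\rho_q(P)^2$, so $\rho_q(P)$ is either zero or at least one. It is therefore enough to find null sequences for which $[F,H]$ is positive on a set of positive $\kappa_P$-measure.

For (i), let $(f_j)$ be a weakly null sequence of unit vectors in $X$. Choose unimodular $g_j$ with $\int g_jf_j\,dm=1$, and put $g_j'=g_j-\ulim g_j$. Then $\int g_j'Pf_j\,dm\to1$. Given $\delta>0$, uniform integrability provides $L$ such that each $f_j$ is within $\delta$ of $f_j\ind_{\{|f_j|\le L\}}$. The weak$^*$ limit of these truncations has $L_1$-norm at most $\delta$. Subtracting it, we obtain uniformly bounded $f_j'$ with $\ulim f_j'=0$ and $\norm{f_j-f_j'}_1\le2\delta$. If $4\delta\norm P<1$, then
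\begin{equation*}
\ulim\int f_j'(x)g_j'(y)\,d\tau_P=\ulim\int g_j'Pf_j'\,dm\ne0 .
\end{equation*}
Taking real or imaginary parts, and changing a sign if necessary, gives the required null sequences with values in $\mathbb R\subset\ell_2$.

For (ii), let $R$ be the reflexive subspace. It has cotype $2$, so it fails to have type $2$ by Kwapie\'n's theorem~\cite{Kwa}. By Khintchine's inequality, for each $j$ there are finitely many $f_{j,i}\in R$ such that the map $\Phi_j=(|f_{j,i}|)_i\colon Z\to\ell_2^+$ satisfies
\begin{equation*}
\int\norm{\Phi_j}\,dm=1,\qquad \Bigl\lVert\int\Phi_j\,dm\Bigr\rVert^2=\sum_i\norm{f_{j,i}}_1^2\le\frac1j .
\end{equation*}
The unit ball of $R$ is uniformly integrable. Let $\omega(s)$ be the supremum of $\int_E|f|\,dm$ over $f$ in this ball and $m(E)\le s$. Averaging over signs $\epsilon_i$, we get
\begin{equation*}
\int_E\norm{\Phi_j}\,dm\le2\,\mathbb E\int_E\Bigl|\sum_i\epsilon_if_{j,i}\Bigr|\,dm\le2\,\omega(m(E))\,\mathbb E\Bigl\lVert\sum_i\epsilon_if_{j,i}\Bigr\rVert_1\le2\,\omega(m(E)).
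\end{equation*}
So the functions $\norm{\Phi_j}$ are uniformly integrable. Choose $L$ such that $F_j=\Phi_j\ind_{\{\norm{\Phi_j}\le L\}}$ satisfies $\norm P\int\norm{\Phi_j-F_j}\,dm\le1/4$ for all $j$, and put $H_j=\Phi_j/(\norm{\Phi_j}+1/4)$. Both are null sequences in $\ell_2^+$. Since $Pf_{j,i}=f_{j,i}$, we have $\Phi_j\le|P|\Phi_j$ coordinatewise. Therefore
\begin{equation*}
\int\ip{F_j(x)}{H_j(y)}\,d\kappa_P\ge\int\ip{|P|\Phi_j}{H_j}\,dm-\frac14\ge\int\frac{\norm{\Phi_j}^2}{\norm{\Phi_j}+1/4}\,dm-\frac14\ge\frac12 .\qedhere
\end{equation*}
\end{proof}

\section{The factorisation theorem}\label{sec:factorisation}

\begin{theorem}\label{thm:factor}
Let $T\in\mathcal L(L_1)$. If $\rs(T)>0$, then the identity of $\ell_1(\RB)$ factors through $T$. If $\rp(T)>0$, then the identity of $\ell_1(\W)$ factors through $T$.
\end{theorem}

We prove the two assertions together. Let $Y=\RB$ if $\cone=\ell_2$, and $Y=\W$ if $\cone=\ell_2^+$. Throughout this section, $\Gamma_j$, $G$ and $R_t$ belong to $Y$, so that $\lambda_j=1$. Write $\kappa=\kappa_T$ and fix $0<c<\rho(T)$.

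Call a Borel set $D\subset Z^2$ \emph{$\beta$-good} if there is a Borel function $\theta\colon D\to[1-\beta,1]$ with the following property. For each group $\Gamma$ in the sequence $(\Gamma_j)$, there are Borel maps $\xi_n,\eta_n\colon Z\to\Gamma$ such that, for all $a,b\in\Gamma$,
\begin{equation}\label{eq:good}
\begin{aligned}
\ind_{\{\xi_n=a\}}\to|\Gamma|^{-1},\quad\ind_{\{\eta_n=b\}}&\to|\Gamma|^{-1}&&\text{weak}^*\text{ in }L_\infty(m),\\
\ind_{\{\xi_n(x)=a,\ \eta_n(y)=b\}}&\to p_\Gamma^{\theta(x,y)}(a,b)&&\text{weak}^*\text{ in }L_\infty(\kappa|_D).
\end{aligned}
\end{equation}
Borel subsets of a $\beta$-good set are $\beta$-good.

\begin{lemma}\label{lem:good}
For all $\beta,\delta\in(0,1)$ there are Borel sets $A,B\subset Z$ and a $\beta$-good set $D\subset A\times B$ with $m(B)<\delta$ and $\kappa(D)>c\,m(A)$.
\end{lemma}
\begin{proof}
Fix $c<c'<\rho(T)$ and $k$ with $(2/3)^k<\delta$. Choose $\alpha>0$ so small that $\beta'=\alpha^{1/4}\le\beta$ and $c'(1-8\beta')(1-\beta')^k>c$. Take $q$ with $(1-\alpha)^q\norm T<\rho(T)-c'$, and then $w,F,H$ for which the integral in~\eqref{eq:rho} exceeds $c'+(1-\alpha)^q\norm T$. The set $\{[F,H]>1-\alpha\}$ has $w\kappa$-measure greater than $c'$. Hence there is a Borel set $A$ such that
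\begin{equation*}
D=\{(x,y):x\in A,\ [F,H](x,y)>1-\alpha\}
\end{equation*}
satisfies $\kappa(D)>c'm(A)$. Let $\sigma$ be the normalised restriction of $\kappa$ to $D$. Both marginals of $\sigma$ are absolutely continuous.

\smallskip\noindent\emph{Step 1: unit vectors.}
We construct maps $\Phi_n,\Psi_n$ from $Z$ to the unit vectors of $\cone$ such that
\begin{equation}\label{eq:unit}
\begin{gathered}
\ip{\Phi_n(x)}{\Phi_n(x')}\to0,\quad\ip{\Psi_n(x)}{\Psi_n(x')}\to0\quad\text{in }(m\otimes m)\text{-measure},\\
\int\norm{\Phi_n(x)-\Psi_n(y)}\,d\sigma\le2\sqrt\alpha .
\end{gathered}
\end{equation}
Testing against products $\varphi(x)\psi(x')$ shows that $\ulim\ip{F_j(x)}{F_j(x')}=0$ in $L_\infty(m\otimes m)$, and likewise for $H$. Apply Mazur's theorem in a sum of five $L_2$-spaces. It gives finitely supported convex weights $(\alpha_{n,j})_j$ for which the averages of
\begin{equation*}
\norm{F_j}^2,\quad\norm{H_j}^2,\quad\ip{F_j(x)}{H_j(y)},\quad\ip{F_j(x)}{F_j(x')},\quad\ip{H_j(x)}{H_j(x')}
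\end{equation*}
converge in norm to $[F]^2$, $[H]^2$, $[F,H]$, $0$ and $0$. These averages are the corresponding expressions for $\widetilde F_n=\bigoplus_j\sqrt{\alpha_{n,j}}F_j$ and $\widetilde H_n=\bigoplus_j\sqrt{\alpha_{n,j}}H_j$.

Add a new coordinate for each dyadic interval of generation $n$. In the coordinate of the interval containing $x$, give $\widetilde F_n(x)$ the entry $(1-\norm{\widetilde F_n(x)}^2)_+^{1/2}$. Do the same for $\widetilde H_n$, using a disjoint set of new coordinates. The resulting vectors have norms at least $1$, and these norms tend to $1$ in measure. Normalise them, and relabel the coordinates by $\N$, to obtain $\Phi_n$ and $\Psi_n$. The first line of~\eqref{eq:unit} holds, and $\ip{\Phi_n(x)}{\Psi_n(y)}\to[F,H]>1-\alpha$ in $\sigma$-measure. So the second line holds after finitely many $n$ are discarded.

\smallskip\noindent\emph{Step 2: symbols.}
We find $\theta\colon D\to[-1,1]$ satisfying~\eqref{eq:good} and
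\begin{equation}\label{eq:theta}
\int(1-\theta)\,d\sigma\le8\sqrt\alpha .
\end{equation}
For negative $r$, we read $p_\Gamma^r$ as the affine extension in $r$. We use the following remark. Suppose that $X_n$ are uniformly bounded random functions, and that $\int\varphi X_n\to0$ in probability for each bounded $\varphi$. Bounded sets are weak$^*$ metrisable, so we can choose realisations with $X_n\to0$ weak$^*$. This can be done for finitely many sequences at once, and inside prescribed events of probability at least $1/2$.

Suppose first that $\cone=\ell_2$, so that $\Gamma=\{-1,1\}$. Let $\gamma$ be an isonormal Gaussian process on $\ell_2$. For unit vectors $u,v$,
\begin{equation*}
\mathbb E\bigl[\sgn\gamma(u)\sgn\gamma(v)\bigr]=\frac2\pi\arcsin\ip uv,\qquad
\mathbb P\bigl(\sgn\gamma(u)\ne\sgn\gamma(v)\bigr)\le\frac{\norm{u-v}}2 .
\end{equation*}
Put $\xi_n=\sgn\gamma(\Phi_n)$ and $\eta_n=\sgn\gamma(\Psi_n)$. By~\eqref{eq:unit}, $\mathbb E(\int\varphi\xi_n\,dm)^2\to0$ for bounded real $\varphi$, and likewise for $\eta_n$. Also $\sigma\{\xi_n(x)\ne\eta_n(y)\}\le2\sqrt\alpha$ with probability at least $1/2$. Choose realisations that satisfy this bound and are weak$^*$ null. Pass to a subsequence along which $\xi_n(x)\eta_n(y)$ has a weak$^*$ limit $\theta$ in $L_\infty(\sigma)$. Then~\eqref{eq:theta} holds, and~\eqref{eq:good} follows by expanding $\frac14(1+a\xi_n(x))(1+b\eta_n(y))$.

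Now suppose that $\cone=\ell_2^+$. Let $(e_i)$ be independent standard exponential variables. For a unit vector $u\in\ell_2^+$, let $\iota(u)$ be the index minimising $e_i/u_i^2$. Almost surely it exists and is unique, and it equals $i$ with probability $u_i^2$. For unit vectors $u,v\in\ell_2^+$ with $u_iv_i>0$, conditioning on $e_i$ gives
\begin{equation*}
\mathbb P(\iota(u)=\iota(v)=i)=\Bigl(\sum_l\max\Bigl\{\frac{u_l^2}{u_i^2},\frac{v_l^2}{v_i^2}\Bigr\}\Bigr)^{-1}.
\end{equation*}
This lies between $\min\{u_i^2,v_i^2\}/\sum_l\max\{u_l^2,v_l^2\}$ and $u_iv_i$. Put $s=\sum_l|u_l^2-v_l^2|\le2\norm{u-v}$. Summing over $i$, we obtain
\begin{equation*}
1-2\norm{u-v}\le\frac{1-s/2}{1+s/2}\le\mathbb P(\iota(u)=\iota(v))\le\ip uv .
\end{equation*}
By~\eqref{eq:unit} and Markov's inequality, we can therefore choose realisations $\xi_n^0=\iota(\Phi_n)$ and $\eta_n^0=\iota(\Psi_n)$ with two properties. The function $r_n=\ind_{\{\xi_n^0(x)=\eta_n^0(y)\}}$ satisfies $\int(1-r_n)\,d\sigma\le8\sqrt\alpha$, and the largest atoms of the laws of $\xi_n^0$ and $\eta_n^0$ under $m$ tend to zero. The largest atoms under $\sigma$ then tend to zero too. Pass to a subsequence along which $r_n\to\theta$ weak$^*$. This gives~\eqref{eq:theta}.

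Given $\Gamma$, let $g\colon\N\to\Gamma$ have independent uniform values, and put $\xi_n=g\circ\xi_n^0$ and $\eta_n=g\circ\eta_n^0$. The indicator in the second line of~\eqref{eq:good} has expectation $p_\Gamma^{r_n}(a,b)$, which tends weak$^*$ to $p_\Gamma^\theta(a,b)$. Its values at $(x,y)$ and $(x',y')$ are independent unless $\{\xi_n^0(x),\eta_n^0(y)\}$ meets $\{\xi_n^0(x'),\eta_n^0(y')\}$, and the $(\sigma\otimes\sigma)$-measure of this exceptional set tends to zero. So its integral against any bounded function has variance tending to zero. The same reasoning under $m$ applies to the first line. The remark above now gives realisations satisfying~\eqref{eq:good}.

\smallskip\noindent\emph{Step 3: small output.}
Remove from $D$ the set where $\theta<1-\beta'$. By~\eqref{eq:theta}, its $\sigma$-measure is at most $8\beta'$. What remains is a $\beta'$-good set $D\subset A\times B$, where $B=Z$, with $\kappa(D)>c'(1-8\beta')m(A)$.

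Use~\eqref{eq:good} for $\Gamma=\Gamma_1=\{-1,1\}$, and put $A_n=A\cap\{\xi_n=1\}$ and $B_n=B\cap\{\eta_n=1\}$. Then
\begin{equation*}
m(A_n)\to\frac{m(A)}2,\qquad m(B_n)\to\frac{m(B)}2,\qquad \kappa\bigl(D\cap(A_n\times B_n)\bigr)\to\int_D\frac{1+\theta}4\,d\kappa .
\end{equation*}
For large $n$, passing to these sets multiplies $m(B)$ by at most $2/3$ and $\kappa(D)/m(A)$ by at least $1-\beta'$. Repeat this $k$ times.
\end{proof}

A good set transmits each symbol with an accuracy $\theta$ that depends on the point $(x,y)$. The next lemma uses the exponential average in $R_t$ to absorb this dependence.

\begin{lemma}\label{lem:block}
For all $t>0$ and $\varepsilon,\delta\in(0,1)$ there are a Borel set $B\subset Z$ with $m(B)<\delta$ and operators $U\colon L_1(G)\to L_1$ and $V\colon L_1\to L_1(G)$ such that
\begin{equation*}
\norm U\le2/c,\qquad\norm V\le1,\qquad V=V\ind_B,\qquad\av{VTU-R_t}\le10\varepsilon .
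\end{equation*}
\end{lemma}
\begin{proof}
Choose $0<\beta\le1/2$ with $(1-\beta)^{1/t}\ge1-\varepsilon$. Lemmas~\ref{lem:good} and~\ref{lem:local} give sets $A,B$ with $m(B)<\delta$, a $\beta$-good set $D\subset A\times B$ with $\kappa(D)>c\,m(A)$, and a function $h$ with $|h|\le\ind_B$, such that
\begin{equation}\label{eq:isolate}
\norm{\kappa(D)^{-1}\ind_A(x)h(y)\tau_T-\sigma}\le\varepsilon .
\end{equation}
Here $\sigma$ is the normalised restriction of $\kappa$ to $D$. Let $m_A$ be the normalised restriction of $m$ to $A$, and put $\varepsilon_j=2^{-j}\varepsilon$.

We choose increasing finite $\sigma$-algebras $\mathcal F_j$ on $D$, $j\ge0$, and Borel maps $\xi_j,\eta_j\colon Z\to\Gamma_j$, $j\ge1$, with the following properties. Write $\theta_j=\mathbb E_\sigma[\theta\mid\mathcal F_{j-1}]$.
\begin{enumerate}
\item $|\theta-\theta_j|\le\varepsilon_j$, and $(\xi_j(x),\eta_j(y))$ is $\mathcal F_j$-measurable.
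\item Under $\sigma$, the conditional law of $(\xi_j(x),\eta_j(y))$ given $\mathcal F_{j-1}$ is within $\varepsilon_j$ of $p_{\Gamma_j}^{\theta_j}$.
\item Under $m_A$, the conditional law of $\xi_j$ given $\xi_1,\ldots,\xi_{j-1}$ is within $\varepsilon_j$ of $m_{\Gamma_j}$.
\end{enumerate}
For (i), make each $\mathcal F_j$ fine enough. Once $\mathcal F_{j-1}$ is fixed, (ii) and (iii) involve finitely many test functions, so they hold for a sufficiently late pair from~\eqref{eq:good}. Let $\xi=(\xi_j)$ and $\eta=(\eta_j)$, which are maps $Z\to G$. By Lemma~\ref{lem:product}, the laws of $\xi$ under $m_A$ and under $\sigma$ are both within $\varepsilon$ of $m_G$.

For a measure $\varsigma$ on $Z^2$, let $\Theta\varsigma$ be the image of $\varsigma\otimes\nu_t$ under $(x,y,\zeta)\mapsto(\xi(x),\eta(y)\zeta)$. We claim that
\begin{equation}\label{eq:absorb}
\norm{\Theta\sigma-\tau_{R_t}}\le7\varepsilon .
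\end{equation}
For $\omega=(x,y)\in D$ and $r=(r_j)\in[0,1]^\N$, let $L(\omega,r)$ be the law of $(\xi(x),\eta(y)\zeta)$ when $\zeta$ has law $\bigotimes_j\pi_{\Gamma_j}^{r_j}$. A number in place of $r$ stands for a constant sequence. Then
\begin{equation*}
\Theta\sigma=\int_D\int_0^\infty t^{-1}e^{-u/t}L(\omega,e^{-u})\,du\,d\sigma(\omega).
\end{equation*}
Put $b=-\log(1-\beta)$, and substitute $s=u-\log\theta(\omega)$ in the inner integral. Since $u\le s\le u+b$, we obtain the inequality of measures
\begin{equation}\label{eq:shift}
\Theta\sigma\ge\int_b^\infty t^{-1}e^{-s/t}L_s\,ds,\qquad L_s=\int_DL\bigl(\omega,e^{-s}/\theta(\omega)\bigr)\,d\sigma(\omega).
\end{equation}
The right side of the inequality has mass $e^{-b/t}\ge1-\varepsilon$.

Fix $s\ge b$, and define $L_s'$ like $L_s$ but with $r_j=e^{-s}/\theta_j(\omega)\in[0,1]$. By (i), this changes $r_j$ by at most $2\varepsilon_j$, so $\norm{L_s-L_s'}\le4\varepsilon$. Consider the joint law of $(\omega,\zeta)$ that defines $L_s'$. The conditional law of $\zeta_1,\ldots,\zeta_j$ given $\omega$ is an $\mathcal F_{j-1}$-measurable product measure. Thus, given $\mathcal F_{j-1}$ and $\zeta_1,\ldots,\zeta_{j-1}$, the point $\omega$ has the same law as it has given $\mathcal F_{j-1}$, and $\zeta_j$ is independent of $\omega$ with parameter $e^{-s}/\theta_j$. By (ii), the conditional law of $(\xi_j,\eta_j\zeta_j)$ is within $\varepsilon_j$ of $p_{\Gamma_j}^{\exp(-s)}$. The product of these last laws is $\tau_{C_s}$. Lemma~\ref{lem:product} gives $\norm{L_s'-\tau_{C_s}}\le\varepsilon$, and hence $\norm{L_s-\tau_{C_s}}\le5\varepsilon$. Now compare~\eqref{eq:shift} with $\tau_{R_t}=\int_0^\infty t^{-1}e^{-s/t}\tau_{C_s}\,ds$. The two remainders have mass at most $\varepsilon$ each, which proves~\eqref{eq:absorb}.

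It remains to define the operators. By the Hahn decomposition, there is a Borel set $E\subset G$ with $\xi_*m_A\le2m_G$ on $E$ and $\xi_*m_A\ge2m_G$ off $E$. Then $m_G(G\setminus E)\le\varepsilon$, and so $\sigma\{\xi(x)\notin E\}\le2\varepsilon$. Let $N$ be a Haar-null Borel set carrying the singular part of $\nu_t*\eta_*m$. Put
\begin{equation*}
Uf=\kappa(D)^{-1}\ind_A\cdot(\ind_Ef)\circ\xi,\qquad (Vg)\,m_G=\ind_{G\setminus N}\bigl(\nu_t*\eta_*(hg\,m)\bigr).
\end{equation*}
The choices of $E$ and $N$ make these operators well defined, with $\norm U\le2m(A)/\kappa(D)\le2/c$, $\norm V\le1$ and $V=V\ind_B$. The kernel of $VTU$ is the restriction of $\Theta\varsigma$ to $G\times(G\setminus N)$, where
\begin{equation*}
\varsigma=\kappa(D)^{-1}\ind_A(x)\ind_E(\xi(x))h(y)\tau_T .
\end{equation*}
By~\eqref{eq:isolate}, $\norm{\varsigma-\sigma}\le3\varepsilon$. Since $\Theta$ is contractive and $\tau_{R_t}(G\times N)=0$, the lemma follows from~\eqref{eq:absorb}.
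\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Take an $\ell_1$-sum of copies of the maps in Proposition~\ref{prop:projection}, keep the notation $J,K$, and relabel the coordinates of the middle space by $i\in\N$. We obtain
\begin{equation*}
J\colon\ell_1(Y)\to\ell_1(L_1(G)),\qquad K\colon\ell_1(L_1(G))\to\ell_1(Y),\qquad KJ=I,\quad\norm J=1,
\end{equation*}
and each component $K_i$ of $K$ satisfies $\norm{K_i(I-R_t)}\to0$ as $t\downarrow0$. Fix $\varepsilon>0$ with $(6\norm K+1)\varepsilon<1$.

Use Lemma~\ref{lem:block} to choose $U_n,V_n,B_n$ successively, with $\av{V_nTU_n-R_{1/n}}\le\varepsilon$. The measures $\omega_n=(|T||U_n|\ind)\,m$ are uniformly bounded and absolutely continuous. We take $m(B_n)$ so small that $\omega_l(B_n)\le2^{-n}\varepsilon$ for $l<n$. The sets $B_n'=B_n\setminus\bigcup_{l>n}B_l$ are then disjoint, and $\omega_n(B_n\setminus B_n')\le\varepsilon$. Rosenthal's lemma gives an infinite set $M$ with $\omega_n(\bigcup_{l\in M\setminus\{n\}}B_l')\le\varepsilon$ for $n\in M$. Define a contraction
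\begin{equation*}
V\colon L_1\to\ell_1(M;L_1(G)),\qquad Vg=(V_l\ind_{B_l'}g)_{l\in M}.
\end{equation*}
Let $I_n$ be the inclusion of the $n$th coordinate. The three estimates above give $\av{VTU_n-I_nR_{1/n}}\le3\varepsilon$ for $n\in M$. By~\eqref{eq:markov}, there are sets $E_n\subset G$ with
\begin{equation}\label{eq:pieces}
m_G(E_n)\ge\tfrac12,\qquad\norm{(VTU_n-I_nR_{1/n})\ind_{E_n}}\le6\varepsilon\qquad(n\in M).
\end{equation}

Choose disjoint infinite sets $M_i\subset M$ such that $\norm{K_i(I-R_{1/n})}\le\varepsilon$ for $n\in M_i$. Independent random translates of the sets $E_n$, $n\in M_i$, cover any given point of $G$ almost surely. By Fubini's theorem, there are therefore $g_n\in G$ and sets $E_n'\subset g_nE_n$ such that, for each $i$, the family $(E_n')_{n\in M_i}$ partitions $G$ up to a null set. Let $\Sigma_n$ be translation by $g_n$. It is its own inverse and commutes with the resolvents. Define
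\begin{equation*}
U(f_i)_i=\sum_i\sum_{n\in M_i}U_n\Sigma_n(\ind_{E_n'}f_i),\qquad
K'(y_n)_{n\in M}=\sum_i\sum_{n\in M_i}K_i\Sigma_ny_n .
\end{equation*}
Then $\norm U\le2/c$ and $\norm{K'}\le\norm K$. The function $\Sigma_n(\ind_{E_n'}f_i)$ is supported in $E_n$. By~\eqref{eq:pieces}, for $f=(f_i)$ the vector $K'VTUf$ is within $6\varepsilon\norm K\norm f$ of
\begin{equation*}
\sum_i\sum_{n\in M_i}K_iR_{1/n}(\ind_{E_n'}f_i),
\end{equation*}
and this sum is within $\varepsilon\norm f$ of $Kf$. Hence $\norm{K'VTUJ-I}<1$, so $K'VTUJ$ is invertible on $\ell_1(Y)$.
\end{proof}

\section{The non-Schur subspaces}\label{sec:non-schur}

We first estimate the seminorms of the semigroup, and use them to tell the spaces apart.

\begin{lemma}\label{lem:semigroup}
Let $u>0$.
\begin{enumerate}
\item For all $d$ and $\lambda$, we have $\rs_q(C_u)\le\exp(-uq\liminf_j\lambda_j)$. In particular, $\rs(C_u)=0$.
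\item If $d_j=\lambda_j=1$ for all $j$, then $\rp_1(C_u)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $F,H$ be normalised null sequences. Let $A,B\subset G$ be cylinders prescribing the first $k$ coordinates. Given $A\times B$, the remaining coordinates are distributed according to the kernel of the semigroup on $\prod_{j>k}\Gamma_j$. On mean-zero functions in $L_2$, that operator has norm $r_k=\exp(-u\min_{j>k}\lambda_j)$. So the mean of $\ip{F_j(x)}{H_j(y)}$ over $A\times B$ is at most
\begin{equation*}
\Bigl\lVert\int F_j\,dm_A\Bigr\rVert\,\Bigl\lVert\int H_j\,dm_B\Bigr\rVert+r_k\Bigl(\int\norm{F_j}^2dm_A\int\norm{H_j}^2dm_B\Bigr)^{1/2},
\end{equation*}
where $m_A,m_B$ are the normalised restrictions of $m_G$. Taking the limit along $\mathcal U$, we see that the mean of $[F,H]$ over $A\times B$ is at most $r_k$. Martingale convergence gives $[F,H]\le\lim_kr_k$ almost everywhere, which proves (i).

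For (ii), Bonami's inequality~\cite[Chapter~III, Theorem~3]{Bon} says that $\norm{C_{u/2}f}_2\le\norm f_p$ for $p=1+e^{-u}<2$. Let $F,H$ be null sequences in $\ell_2^+$, with coordinates $f_{j,i}$ and $h_{j,i}$. Then
\begin{equation*}
\int\ip{F_j(x)}{H_j(y)}\,d\kappa_{C_u}=\sum_i\int C_{u/2}f_{j,i}\,C_{u/2}h_{j,i}\,dm_G\le\Bigl(\sum_i\norm{f_{j,i}}_p^2\sum_i\norm{h_{j,i}}_p^2\Bigr)^{1/2}.
\end{equation*}
With $\vartheta=2/p-1>0$, H\"older's inequality gives
\begin{equation*}
\sum_i\norm{f_{j,i}}_p^2\le\Bigl\lVert\int F_j\,dm_G\Bigr\rVert^{2\vartheta}\Bigl(\int\norm{F_j}^2\,dm_G\Bigr)^{1-\vartheta}.
\end{equation*}
This tends to zero along $\mathcal U$, and the same holds for $H$. So the nonnegative function $[F,H]$ vanishes.
\end{proof}

\begin{proposition}\label{prop:models}
\leavevmode
\begin{enumerate}
\item The space $\RB$ contains $\ell_2$, and all its reflexive subspaces are isomorphic to Hilbert spaces.
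\item The space $\W$ contains $\ell_p$ for $1\le p\le2$, and it is not isomorphic to $L_1$.
\item If $\lambda_j\to\infty$, then $\X_{d,\lambda}$ has the Schur property.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $\lambda_j=1$ for all $j$, and let $f$ be a finite sum of mean-zero functions, each depending on one coordinate. Then $R_tf=(1+t)^{-1}f$, so the norm of $f$ in $\X_{d,\lambda}$ is a fixed multiple of $\norm f_1$. As observed in~\cite{Acu}, the coordinate functions therefore span $\ell_2$ in $\RB$. For $1<p\le2$, independent symmetric $p$-stable variables span $\ell_p$ in $L_1$. By a small perturbation, so do suitable independent mean-zero simple variables whose probabilities are dyadic rationals. These can be realised on distinct factors $\Gamma_j=\{-1,1\}^j$, so $\W$ contains $\ell_p$. It contains $\ell_1$ by~\cite{Pel}.

For $\RB$, Lemmas~\ref{lem:approx} and~\ref{lem:semigroup}(ii) give $\rp_1(Q)=0$. Thus Proposition~\ref{prop:detect}(ii) completes the proof of (i). If $\lambda_j\to\infty$, then Lemmas~\ref{lem:approx} and~\ref{lem:semigroup}(i) give $\rs_1(Q)=0$, and Proposition~\ref{prop:detect}(i) proves (iii).

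Finally, suppose that $\W\cong L_1$. The same two lemmas give $T\in\mathcal L(L_1)$ with $\rs(T)=0$ and $\av{I-T}<1$. The inequality forces $\kappa_T$ to give positive mass to the diagonal. For the Rademacher sequence $F$ we have $[F,F]=1$ on the diagonal. Taking $w=\ind$ in~\eqref{eq:rho} gives $\rs(T)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If the range $X$ of a projection $P$ fails the Schur property, then $\rs(P)\ge1$ by Proposition~\ref{prop:detect}. By Theorem~\ref{thm:factor}, $X$ contains a complemented copy of $\RB$. The converse holds because $\RB$ contains $\ell_2$.
\end{proof}

The last assertion of Theorem~\ref{thm:B} needs a separate argument. Let $\Delta=\{0,1\}^\N$, let $\mathcal D_n$ be its partition into cylinders of length $n$, and let $h_I$ be the Haar function of a cylinder $I$, with $|h_I|=\ind_I$. The dyadic Hardy space $H^p$ is the completion of the span of these functions under the norm
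\begin{equation*}
\Bigl\lVert\sum a_Ih_I\Bigr\rVert_{H^p}=\Bigl\lVert\Bigl(\sum|a_I|^2\ind_I\Bigr)^{1/2}\Bigr\rVert_p .
\end{equation*}
For $1<p<\infty$, it is isomorphic to $L_p[0,1]$, by the unconditionality of the Haar system.

\begin{proposition}\label{prop:Lp}
If a complemented subspace $X$ of $L_1$ contains $H^p$ for some $1\le p<2$, then $X\cong L_1$.
\end{proposition}
\begin{proof}
Let $P$ be a projection onto $X$, and let $f_I\in X$ be the image of $h_I$ under an isomorphic embedding. For $I\in\mathcal D_k$ and $n\ge k$, let $\Lambda_n(I)$ be the sum of the functions $|f_{I'}|^2$ over $I'\in\mathcal D_n$ with $I'\subset I$. Let $\Lambda$ be any convex combination of the $\Lambda_n$ with $n\ge k$. Khintchine's and Minkowski's inequalities give
\begin{equation}\label{eq:square}
\int\Bigl(\sum_{I\in\mathcal D_k}a_I^2\Lambda(I)\Bigr)^{1/2}dm\asymp\Bigl(2^{-k}\sum_{I\in\mathcal D_k}|a_I|^p\Bigr)^{1/p},\qquad
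\Lambda(I)^{1/2}\le|P|\bigl(\Lambda(I)^{1/2}\bigr),
\end{equation}
for real $a_I$, with constants depending only on the embedding. The image of the unit ball of the Hilbert space $H^2$ is weakly compact in $L_1$. Each $\Lambda(\Delta)^{1/2}$ is at most twice an average of moduli of functions in this image. Hence all the functions $\Lambda(I)^{1/2}$ form a uniformly integrable family.

By~\cite[Lemma~A1.1]{DS}, every sequence of nonnegative measurable functions has convex combinations of its tails that converge almost everywhere in $[0,\infty]$. A diagonal argument gives convex combinations of the tails of $(\Lambda_n)$ that converge almost everywhere for every $I$. The limits are finite by Fatou's lemma, and the square roots converge in $L_1$. The limit, again denoted by $\Lambda$, satisfies~\eqref{eq:square} for all $k$. For almost every $x$, its value at $x$ is additive on cylinders and so extends to a finite measure $\Lambda^x$ on $\Delta$.

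The set $B$ of points $y$ for which $\Lambda^y$ has an atom has positive measure. Suppose otherwise, and let the $a_I$ be independent, equal to $1$ with probability $s$ and to $0$ otherwise. For almost every $x$, the variance of $\sum_{I\in\mathcal D_k}a_I\Lambda^x(I)$ tends to zero, so this sum tends to $s\Lambda^x(\Delta)$ in probability. Taking expectations in~\eqref{eq:square} gives
\begin{equation*}
s^{1/2}\int\Lambda(\Delta)^{1/2}\,dm\le Cs^{1/p}\qquad(0<s<1).
\end{equation*}
This is impossible, because the integral is positive and $p<2$.

By the Lusin--Novikov theorem, there are countably many Borel maps $\phi_i\colon A_i\to\Delta$ such that the atoms of $\Lambda^x$ are exactly the points $\phi_i(x)$ with $x\in A_i$. Choose also a Borel map $\psi\colon Z\to\Delta$ such that $\psi(y)$ is an atom of $\Lambda^y$ for $y\in B$. By~\eqref{eq:square}, any fixed point of $\Delta$ is an atom of $\Lambda^x$ only for a null set of $x$. So each $\phi_i$ has a nonatomic distribution.

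Disintegrate $\kappa_P$ in the second variable, so that $|P|f(y)=\int f\,d\kappa_y$. For almost every $y\in B$, the inequality in~\eqref{eq:square} holds at $y$ for all $I$, with finite right side. Letting $I$ decrease to $\psi(y)$, we obtain
\begin{equation*}
0<\Lambda^y(\{\psi(y)\})^{1/2}\le\int\Lambda^x(\{\psi(y)\})^{1/2}\,d\kappa_y(x).
\end{equation*}
Hence, for some $i$ and $\phi=\phi_i$, the set $D_0=\{(x,y)\in A_i\times B:\phi(x)=\psi(y)\}$ has positive $\kappa_P$-measure.

Apply Lemma~\ref{lem:local} to $D_0$, with $\varepsilon=1/4$ and a small $c>0$, to obtain $A$, $h$ and $D$. Let $\alpha$ be the law of $\phi(x)=\psi(y)$ under the normalised restriction of $\kappa_P$ to $D$. It is nonatomic, and $\phi_*(m|_A)\le c^{-1}\kappa_P(D)\alpha$. Thus $Uf=\kappa_P(D)^{-1}\ind_A\cdot f\circ\phi$ defines an operator $L_1(\alpha)\to L_1$. Let $Vg$ be the density of the absolutely continuous part of $\psi_*(hg\,m)$ with respect to $\alpha$. Computing the kernel as in Lemma~\ref{lem:block}, we get $\av{VPU-I}\le1/4$. By~\eqref{eq:markov}, there is a set $E$ of positive $\alpha$-measure such that $\ind_EVPU\ind_E$ is invertible on $L_1(E,\alpha)\cong L_1$. So $X$ contains a complemented copy of $L_1$, and the decomposition method applies.
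\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Proposition~\ref{prop:models} shows that $\W$ is isomorphic to neither $\RB$ nor $L_1$, and that (iii) implies (ii). Clearly (ii) implies (i). Proposition~\ref{prop:detect}(ii) and Theorem~\ref{thm:factor} show that (i) implies (iii). The last assertion is Proposition~\ref{prop:Lp}.
\end{proof}

The three possibilities listed after Theorem~\ref{thm:B} follow, since $L_1$ has cotype $2$ and so contains no $\ell_p$ with $p>2$.

\begin{corollary}\label{cor:primary}
Let $Y$ be $\RB$ or $\W$. Then $Y\cong\ell_1(Y)$, the space $Y$ is primary, and $\mathcal L(Y)$ has a unique maximal ideal. Every complemented subspace of $\RB$ either has the Schur property or is isomorphic to $\RB$.
\end{corollary}
\begin{proof}
Let $\rho$ be the seminorm corresponding to $Y$. Propositions~\ref{prop:models} and~\ref{prop:detect} give $\rho(Q)\ge1$. By Theorem~\ref{thm:factor}, $Y\cong\ell_1(Y)\oplus Y'$ for some $Y'$, and therefore $Y\cong\ell_1(Y)\oplus Y\cong\ell_1(Y)$.

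The set $\mathcal M=\{T\in\mathcal L(Y):\rho(JTK)=0\}$ is a proper ideal by Proposition~\ref{prop:submult}. By Theorem~\ref{thm:factor}, $I_Y$ factors through every operator outside $\mathcal M$, so $\mathcal M$ contains every proper ideal. If $Y=Y_1\oplus Y_2$, then one of the two projections lies outside $\mathcal M$. Its range contains a complemented copy of $Y$, and is isomorphic to $Y$ by the decomposition method. The last assertion follows in the same way from Theorem~\ref{thm:A}.
\end{proof}

\section{The Schur subspaces}\label{sec:schur}

In this section $d_j=1$ for all $j$, and we write $\X_\lambda$ for $\X_{d,\lambda}$. The next lemma is the reason for using integer rates $\lambda_j$. It does not cover the particular Schur example of~\cite{Acu}, whose rates are not integers.

\begin{lemma}\label{lem:integer}
The space $\X_\lambda$ is isometric to a complemented subspace of $\RB$.
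\end{lemma}
\begin{proof}
Partition $\N$ into sets $I_j$ with $|I_j|=\lambda_j$, and define a surjective homomorphism $\varpi\colon G\to G$ by $\varpi(x)_j=\prod_{i\in I_j}x_i$. The isometry $f\mapsto f\circ\varpi$ of $L_1(G)$ intertwines the resolvents of $\X_\lambda$ with those of $\RB$, as one checks on characters. Convolution with the Haar measure of $\ker\varpi$ is a contractive projection onto its range and commutes with the resolvents of $\RB$. So the isometry and the projection restrict to $\X_\lambda$ and $\RB$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We begin with the second assertion. Let $P_i$ be a projection onto $X_i$. It is not representable, since otherwise $X_i$ would embed in $\ell_1$ and have the Radon--Nikod\'ym property. So the singular part of $\tau_{P_i}$ has norm $c_i>0$.

Let $N_i$ be an $(m\otimes m)$-null set carrying this singular part, and write $\kappa_{P_i}=s_i\tau_{P_i}$ with $|s_i|=1$. Approximating $s_i\ind_{N_i}$ in $L_2(\kappa_{P_i}+m\otimes m)$ gives step functions $\Psi$ on product partitions with $|\Psi|\le1$, with $|\int\Psi\,d\tau_{P_i}|\ge c_i/2$, and with arbitrarily small norm in $L_2(m\otimes m)$. For each such function, fix a finite representation $\Psi(x,y)=\sum_l\varphi_l(x)\psi_l(y)$ and put $b(\Psi)=\sum_l\norm{\varphi_l}_2\norm{\psi_l}_2$.

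Let $(i(k))_{k\ge1}$ list every index infinitely often. At stage $k$, put $D_k=2^{n_1+\cdots+n_{k-1}}$. Choose, in this order, a function $\Psi_k$ as above for $P_{i(k)}$, an integer $a_k>a_{k-1}$ (where $a_0=0$), and an integer $n_k$, such that
\begin{equation*}
\sqrt{D_k}\,\norm{\Psi_k}_2\le\frac1k,\qquad e^{-a_k/k}\,b(\Psi_k)\le\frac1k,\qquad n_k\ge k^2e^{2ka_k}.
\end{equation*}
Let $\lambda$ consist of consecutive blocks, the $k$th of which repeats $a_k$ exactly $n_k$ times. By Proposition~\ref{prop:models} and Lemma~\ref{lem:integer}, $\X_\lambda$ has the Schur property and embeds complementably in $\RB$.

Failure of the Radon--Nikod\'ym property follows from the singularity argument of~\cite{Acu}. Let $M_k(x)$ be the average of the coordinates of $x$ in the $k$th block, and let $N$ be the set where $M_k>e^{-ka_k}/2$ for all large $k$. The variance of $M_k$ is at most $1/n_k$ under $m_G$ and under each $\mu_u$. Its mean is zero under $m_G$, and at least $e^{-ka_k}$ under $\mu_u$ when $k\ge u$. Chebyshev's inequality and the Borel--Cantelli lemma give $m_G(N)=0$ and $\mu_u(N)=1$ for all $u$. Thus $\tau_{R_1}$ is carried by the null set $\{(x,y):xy\in N\}$, and $R_1$ is not representable. But $R_1$ is the composition of $K_0\colon L_1(G)\to\X_\lambda$ with the inclusion into $L_1(G)$. So $\X_\lambda$ fails the Radon--Nikod\'ym property.

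Let $\mathcal I$ be the set of $T\in\mathcal L(L_1)$ with $\int\Psi_k\,d\tau_T\to0$. It is a linear subspace, closed for $\av\cdot$, and it contains no $P_i$. We claim that it contains every operator $VC_uU$ with $u>0$.

Suppose first that $U$ and $V$ are also bounded on $L_2$, and let $L$ be the product of their $L_2$-norms. Let $\mathbb E_k$ be the conditional expectation onto the first $k-1$ blocks, which has rank $D_k$. The operator $VC_u\mathbb E_kU$ has Hilbert--Schmidt norm at most $L\sqrt{D_k}$. The operator $VC_u(I-\mathbb E_k)U$ has $L_2$-norm at most $Le^{-ua_k}$. Hence, for $k\ge1/u$,
\begin{equation*}
\Bigl|\int\Psi_k\,d\tau_{VC_uU}\Bigr|\le L\sqrt{D_k}\,\norm{\Psi_k}_2+Le^{-ua_k}b(\Psi_k)\le\frac{2L}k .
\end{equation*}
For general $U$ and $V$, put $U_n=\ind_{\{|U|\ind\le n\}}U$ and $V_n=\ind_{\{|V|\ind\le n\}}V$. These operators are bounded on $L_1$ and $L_\infty$, and hence on $L_2$. Moreover,
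\begin{equation*}
\av{VC_uU-V_nC_uU_n}\le\norm V\int_{\{|U|\ind>n\}}|U|\ind\,dm_G+\int_{\{|V|\ind>n\}}|V|C_u|U|\ind\,dm\longrightarrow0 .
\end{equation*}
This proves the claim. By Lemma~\ref{lem:approx}, $\mathcal I$ contains every operator that factors through $I_{\X_\lambda}$. So no $P_i$ does, and $\X_\lambda$ contains no complemented copy of any $X_i$.

For the first assertion, let $X$ be infinite dimensional, complemented in $L_1$, and not isomorphic to $\ell_1$. If $X$ has the Schur property, then $X$ itself will do, because it fails the Radon--Nikod\'ym property by~\cite{LS}. Otherwise Theorem~\ref{thm:A} gives a complemented copy of $\RB$ in $X$, and this copy contains a complemented copy of the space $\X_\lambda$ just constructed.
\end{proof}

\end{document}
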